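# Crystalline Order in the Transverse Field Ising Model on the Kagome Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a longitudinal field $0<h<4J$, the classical ground states of the kagome Ising antiferromagnet form the extensively degenerate kagome ice. Perturbation theory suggests that a transverse field $\Gamma$ selects a crystal from this manifold. Quantum annealing and quantum Monte Carlo simulations instead found an ice regime without long-range order, followed by a crossover to a paramagnet. We settle the question at zero temperature and weak transverse field. We prove that the ground state has $\sqrt3\times\sqrt3$ long-range order whenever $0<\Gamma\le c\min(h,4J-h)$, where $c>0$ is an absolute constant. A true phase transition therefore separates the plateau from the paramagnet. We also prove that no other nonzero ordering vector can occur at any $h$ and $\Gamma>0$. The proof treats the full spin Hamiltonian, including its virtual monopoles. It combines reflection positivity with the fact that the imaginary-time history of a half-plane determines the spins beyond it.

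## I. INTRODUCTION

Geometric frustration can leave a classical magnet with exponentially many ground states. Quantum fluctuations may then select an ordered state, or they may fail to do so. A standard test case is the kagome Ising antiferromagnet,

$$H=J\sum_{\langle e,e'\rangle}\sigma^z_e\sigma^z_{e'}+h\sum_e\sigma^z_e-\Gamma\sum_e\sigma^x_e,\qquad J,\Gamma>0. \tag{1}$$

The sign of $\Gamma$ is a convention. For $\Gamma=0$ and $0<h<4J$, each triangle has exactly one up spin. These ice states are the dimer coverings of the honeycomb lattice.

Moessner, Sondhi and Chandra proposed that a small $\Gamma$ orders the dimers [1]. Sixth-order perturbation theory gives the honeycomb quantum dimer model [1,3], whose ground state is found numerically to have plaquette order [2]. Narasimhan, Humeniuk, Roy and Drouin-Touchette simulated Eq. (1) with a quantum annealer and with quantum Monte Carlo [4]. They saw no long-range order and described the end of the ice regime as a crossover. Following work on a related model [5], they suggested that the degeneracy might survive, while leaving open an ordered phase at lower temperature. A recent study on digital hardware also works at temperatures that do not resolve the ice states [6]. We know of no earlier proof of order for Eq. (1) in this regime.

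Here we give one. Let $\mathcal L$ be the triangular lattice of hexagon centers. Let $\pm Q$ be the corners of its Brillouin zone, which are equivalent to the points $\pm2K$ of Ref. [4]. Let $\langle\cdot\rangle$ be any limit point, as $L\to\infty$, of the ground states on the tori $\mathcal L/L\mathcal L$. Set $\Delta=\min(h,4J-h)$.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. If $0<h<4J$ and $0<\Gamma\le c\Delta$, there is a function $\Phi$ of finitely many $\sigma^z_e$, with $\|\Phi\|\le1$, whose translates satisfy*

$$\big|\langle\Phi_x\Phi_y^\dagger\rangle-e^{iQ\cdot(x-y)}\big|\le\tfrac12\qquad\text{for all }x,y\in\mathcal L. \tag{2}$$

**Theorem 2.** *Let $h$ and $\Gamma>0$ be arbitrary, and let $d(q)$ be the distance from $q$ to $\{0,\pm Q\}$. Away from these three points, the structure factor of any function of finitely many $\sigma^z_e$ is at most $\mathrm{const}/d(q)^2$. In particular it has no other Bragg peaks.*

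The proof uses several known ideas. These are reflection positivity and chessboard estimates [7], infrared bounds from reflections through sites [8], and the principle that bounded fluctuations force a crystal [9]. The main new step is a quantitative lattice analogue of the timelike tube theorem [10]. Together with reflection positivity, it rules out the slowly relaxing local modes that a surviving degeneracy would produce.

Section II sets up the tools, and Sec. III proves both theorems. Section IV discusses the scope of the results. The appendices prove the lemmas of Sec. II.

## II. METHODS

Throughout, $C$ denotes an absolute constant and $\Lambda$ a constant that depends on $J,h,\Gamma$. Both may change from line to line.

### A. Geometry and worldlines

The lines of $\mathcal L$, which we call *mirrors*, cut the plane into triangular *cells* $v$. Each side $e$ carries one spin, and two spins interact when they belong to the same cell. Cells and sides are the vertices and edges of the honeycomb lattice. Reflection in any mirror is a symmetry of $H$, and no bond crosses a mirror.

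Let $a_1,a_2$ be a basis of $\mathcal L$ at $60^\circ$. The vectors $t_1=2a_2-a_1$ and $t_2=2a_1-a_2$ are perpendicular to $a_1$ and $a_2$, respectively. They generate the $\sqrt3\times\sqrt3$ sublattice $\mathcal L_0$. We fix $Q$ by $Q\cdot a_2=-Q\cdot a_1=2\pi/3$. Then

$$C^{-1}d(q)^2\le\sum_{j=1,2}|1-e^{iq\cdot t_j}|^2\le C\,d(q)^2. \tag{3}$$

On a torus, the ground state $\Psi$ is unique and positive in the $\sigma^z$ basis. Its imaginary-time correlations are the moments of the usual probability measure on worldlines $\sigma_e(\tau)=\pm1$.

Consider a box $B\times(-s,s)$, with $B$ a finite set of spins. Conditioned on the outside, the law in the box depends only on the adjacent worldlines and the endpoint values. Its density with respect to a fixed reference measure is bounded uniformly in $L$. Along a subsequence, the expectations of all bounded local functions therefore converge.

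We write $\mathbb P$ and $\mathbb E$ for the limit. It has the same conditional laws in boxes, and it reproduces $\langle\cdot\rangle$ at $\tau=0$. It is invariant under time translations and all lattice symmetries.

Let $T_x$ be translation by $x\in\mathcal L$. The structure factor of $f\in L^2(\mathbb P)$ is the measure $\nu_f$ on the Brillouin zone defined by

$$\Big\|\sum_x\alpha(x)T_xf\Big\|_2^2=\int|\hat\alpha(q)|^2\,\nu_f(dq)$$

for finitely supported $\alpha$. Let $\|f\|_*$ be the smallest number with $\nu_f\le\|f\|_*^2\,dq$, where $dq$ is normalized. This is a seminorm, possibly infinite, and it is lower semicontinuous in $L^2$.

### B. Seeing across a mirror

Call a spin *left* of a mirror $m$ if it lies in the closed half-plane on a chosen side. Let $\theta$ be the reflection in $m$. The first lemma replaces any local observable by one supported on the left.

**Lemma 1.** *Let $f$ be a real function of the time-zero spins within distance $R\ge1$ of a point of $m$, with $|f|\le1$. For $0<\delta\le1$, there are a $\theta$-symmetric box $B\times(-1,1)$ containing the support of $f$ and a real polynomial $O$ in the left variables $\sigma_e(\tau)$ in this box, such that*

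$$\big|\mathbb E[O-f\mid\text{outside the box}]\big|\le\delta,\qquad\|O\|_\infty\le(\Lambda/\delta)^{C^R}.$$

*The first bound holds for every outside configuration. It can also be achieved, in a suitable box, when $f$ is any polynomial in spins at several times.*

The rhombic torus is not cut in two by a mirror, so reflection positivity of the limit needs proof.

**Lemma 2.** *For every mirror, $\mathbb E[F\,\theta F]\ge0$ for all bounded real local functions $F$ of the left worldlines.*

Both lemmas hold for all $h$ and $\Gamma>0$. They are proved in Appendices A and B.

We call $f$ *odd of radius $R$* if it is a real function of the time-zero spins within distance $R$ of a point of some mirror, and $\theta f=-f$ for that mirror.

### C. A height function with virtual monopoles

Put $n_e=(1+\sigma_e)/2$ and $N_v=\sum_{e\in v}n_e$. Assign half of each Zeeman term to each adjacent cell. Relative to the ice states, a cell with $N_v=0,1,2,3$ has energy

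$$4J-h,\quad0,\quad h,\quad4J+2h.$$

A cell with $N_v\ne1$ is a *defect*. On the plateau it costs between $\Delta$ and $12J$.

Defects have positive density for every $\Gamma>0$, so the usual dimer height is not defined. We instead construct dressed occupations $\tilde n_e$ with $\sum_{e\in v}\tilde n_e=1$ in every cell. They define a height $\varphi$ on $\mathcal L$, up to an additive constant. The height increases by $\tilde n_e-\frac13$ along a side $e$ traversed counterclockwise around its upward cell.

Put $F_j=\varphi(t_j)-\varphi(0)$. Up to sign, $F_j=\tilde n_e-\tilde n_{e'}$ for two sides exchanged by the mirror that bisects the segment from $0$ to $t_j$.

**Lemma 3.** *For every sufficiently small $\gamma>0$ there is $c(\gamma)>0$ such that the following holds if $0<h<4J$ and $\Gamma\le c(\gamma)\Delta$. There are dressed occupations, which are functions of the equal-time configuration and covariant under lattice symmetries, with these properties.*

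*(a) $F_j=\sum_{R\ge1}f_R$ in $L^2$, where $f_R$ is odd of radius $CR$ and*
$$\|f_R\|_\infty\le CR^3,\qquad\|f_R\|_2\le\Lambda R^3\gamma^{R/2}.$$

*(b) If $g$ is finitely supported with $\sum_xg(x)=0$, then $W=\sum_xg(x)\varphi(x)$ satisfies*
$$\|W(\tau)-W(0)\|_2^2\le\Lambda\,|\tau|\sum_x|g(x)|^2.$$

*(c) For all $x,y\in\mathcal L$, the identity $e^{2\pi i(\varphi(x)-\varphi(y))}=e^{iQ\cdot(x-y)}$ holds with probability at least $7/8$.*

This is proved in Appendices C and D.

## III. RESULTS

### A. Relaxation of odd observables

Define the time average $A_Mf=M^{-1}\sum_{j=0}^{M-1}f(3j)$, where $f(\tau)$ is $f$ evaluated at time $\tau$.

**Lemma 4.** *If $f$ is odd of radius $R$, then $\|A_Mf\|_2\le\Lambda^\kappa M^{-1/\kappa}\|f\|_\infty$, with $\kappa=C^R$.*

*Proof.* Assume $|f|\le1$ and take $O$ from Lemma 1, so that $\|O\|_\infty\le(\Lambda/\delta)^k$ with $k=C^R$. Let $O_j$ and $f_j$ be the shifts of $O$ and $f$ by time $3j$. Their boxes are disjoint, and they are conditionally independent given the complement of their union.

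In conditional expectation, $O_j$ is within $\delta$ of $f_j$. By symmetry, $\theta O_j$ is within $\delta$ of $-f_j$. Hence

$$\mathbb E[O_i\,\theta O_j]\le-\mathbb E[f_if_j]+3\delta\qquad(i\ne j).$$

Lemma 2, applied to $F=\sum_jO_j$, gives

$$0\le M\|O\|_\infty^2-\sum_{i\ne j}\mathbb E[f_if_j]+3\delta M^2.$$

Therefore

$$\|A_Mf\|_2^2\le\frac{1+(\Lambda/\delta)^{2k}}M+3\delta.$$

Choose $\delta=M^{-1/(2k+1)}$ and enlarge the constants. ∎

### B. Structure factor

We next turn this local bound into a bound at every wave vector.

**Lemma 5.** *If $f$ is odd of radius $R$, then, with $\kappa=C^R$,*

$$\|A_Mf\|_*\le CR^2\min\big\{\|f\|_2,\ \Lambda^\kappa M^{-1/\kappa}\|f\|_\infty\big\}.$$

*Proof.* By rotation, take the mirror of $f$ parallel to $a_1$. Write $\nu$ for the structure factor of $A_Mf$. Use the coordinates $q_j=q\cdot a_j$. Let $\mathcal P_1$ average a measure over $q_2$ at fixed $q_1$, and let $\mathcal P_2$ do the reverse. We first show that

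$$\nu\le CR\,\mathcal P_1\nu. \tag{4}$$

Let $\mathcal V$ be the real span of the translates of $A_Mf$ along $a_1$, and let $T=T_{t_1}$. We have $T^n=\theta_n\theta$, where $\theta_n$ is the reflection in a parallel mirror $n$ rows away. For $n\ge n_0=\lceil CR\rceil$, all of $\mathcal V$ is supported on one side of that mirror. By oddness and Lemma 2,

$$\rho_n(Y,Y')=-\mathbb E[Y\,T^nY']=\mathbb E[Y\,\theta_nY']$$

is then a positive semidefinite symmetric form on $\mathcal V$.

The sequence $\mathbb E[Y\,T^nY]$ is positive definite in $n$, so its Fejér sums are nonnegative. This gives

$$\sum_{n\ge n_0}\rho_n(Y,Y)\le n_0\|Y\|_2^2.$$

Now take finitely many $Y_n\in\mathcal V$ and expand $\|\sum_nT^nY_n\|_2^2$. For pairs at distance $k\ge n_0$, use $2|\rho_k(Y,Y')|\le\rho_k(Y,Y)+\rho_k(Y',Y')$. For closer pairs, use Cauchy–Schwarz. The result is

$$\Big\|\sum_nT^nY_n\Big\|_2^2\le4n_0\sum_n\|Y_n\|_2^2.$$

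Apply this separately to the even and odd rows of $\mathcal L$, and to the real and imaginary parts of $\alpha$. We obtain $\int|\hat\alpha|^2d\nu\le8n_0\int|\hat\alpha|^2\,d(\mathcal P_1\nu)$ for all $\alpha$, which is Eq. (4).

Next write $T_{t_2}=\theta''\theta'$, using two adjacent mirrors parallel to $a_2$ near the support of $f$. Then

$$(1-T_{t_2})f=f'+f'',\qquad f'=(1-\theta')f,\qquad f''=(1-\theta'')\theta'f. \tag{5}$$

Both terms are odd of radius $CR$, and their $L^2$ and $L^\infty$ norms are at most twice those of $f$. Let $\nu'$ and $\nu''$ be the structure factors of their time averages, and put $w=\max(\|A_Mf'\|_2,\|A_Mf''\|_2)$. Equation (4) in the second direction gives

$$\mathcal P_1\nu'\le CR\,\mathcal P_1\mathcal P_2\nu'\le CR\,w^2dq,$$

and the same bound for $\nu''$.

Let $N=\{q:|1-e^{iq\cdot t_2}|<\eta\}$. Since $q\cdot t_2=2q_1-q_2$, this set fills at most a fraction $\eta$ of each circle of fixed $q_1$. On $N$ we use Eq. (4). Off $N$, Eq. (5) gives $\nu\le2\eta^{-2}(\nu'+\nu'')$. Hence

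$$\mathcal P_1\nu\le CR\eta\,\mathcal P_1\nu+CR\,\eta^{-2}w^2dq.$$

Take $\eta=1/(2CR)$ and absorb the first term, which is a finite measure. Equation (4) then gives $\nu\le CR^4w^2dq$. Finally, bound $w$ either by $2\|f\|_2$ or by Lemma 4. ∎

*Proof of Theorem 2.* It suffices to treat real $f$. The decomposition (5) holds for any local $f$, and there is an analogous one for $t_1$. By Lemma 5 with $M=1$, each measure $|1-e^{iq\cdot t_j}|^2\nu_f$ has bounded density. Now use Eq. (3). ∎

### C. Dimer ordering

*Proof of Theorem 1.* We split $F_j$ into a slow part $A_MF_j$ and a fast remainder, and let $M$ depend on the wave vector.

**Slow part.** Apply Lemma 5 to each $f_R$ of Lemma 3(a), with $\kappa_R=C^R\ge2$. Bound the minimum by the geometric mean with weights $1-1/\kappa_R$ and $1/\kappa_R$. This gives

$$\|A_MF_j\|_*\le s(M):=\Lambda\sum_{R\ge1}R^5\gamma^{R/4}M^{-1/\kappa_R^2}.$$

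Summing over dyadic $M$,

$$\sum_{k\ge0}s(2^k)\le\Lambda\sum_{R\ge1}R^5\gamma^{R/4}\kappa_R^2. \tag{6}$$

The base of the exponential $\kappa_R$ is an absolute constant. We can therefore fix an absolute $\gamma$ for which Eq. (6) converges. This fixes $c=c(\gamma)$.

**Fast part.** The sum $W=\sum_x\alpha(x)T_xF_j$ has the form required in Lemma 3(b), with $g(x)=\alpha(x-t_j)-\alpha(x)$. So $\|W-A_MW\|_2^2\le\Lambda M\sum_x|g(x)|^2$. Combining the two parts, we have for every $M$

$$\nu_{F_j}(dq)\le\big[2s(M)^2+\Lambda M\,d(q)^2\big]dq.$$

In particular, $\nu_{F_j}$ has no atoms. On the shell $2^{-k-1}<d(q)\le2^{-k}$, take $M=2^k$. The shell has area at most $C4^{-k}$, so

$$\int\frac{\nu_{F_j}(dq)}{d(q)^2}\le\Lambda+\Lambda\sum_{k\ge0}\big[s(2^k)^2+2^{-k}\big]<\infty. \tag{7}$$

**A stationary height.** Put $D_j=T_{t_j}-1$. Since the $F_j$ are gradients, $D_1F_2=D_2F_1$. By Eqs. (3) and (7),

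$$u=(D_1^\dagger D_1+D_2^\dagger D_2)^{-1}(D_1^\dagger F_1+D_2^\dagger F_2)$$

is a square-integrable real function of the time-zero configuration, and $D_ju=F_j$.

Thus $\varphi(x)-T_xu$ is constant on each of the three cosets of $\mathcal L_0$. Fix the additive constant in $\varphi$ by requiring that these three values sum to zero. This rule commutes with translations, so $\varphi(x)=T_x\varphi(0)$.

**The order parameter.** Put $\Phi^\infty=e^{2\pi i\varphi(0)}$. By Lemma 3(c),

$$\big|\mathbb E[\Phi^\infty_x\overline{\Phi^\infty_y}]-e^{iQ\cdot(x-y)}\big|\le\tfrac14\qquad\text{for all }x,y.$$

Let $\Phi$ be the conditional expectation of $\Phi^\infty$ given the time-zero spins in a ball. For a large enough ball, martingale convergence gives $\|\Phi-\Phi^\infty\|_2\le\frac18$. Since $|\Phi|\le1$, Eq. (2) follows. ∎

### D. A transition rather than a crossover

Equation (2) shows that $\Phi$ has a Bragg peak at a zone corner, with weight at least $1/2$. The state is therefore not ergodic under $\mathcal L_0$. Its ergodic components are ground states, and they include states in which the expectation of $\Phi_x$ is modulated at that corner. The three translates of such a state are distinct.

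For $\Gamma\ge C(J+|h|)$, Eq. (1) is a weak finite-range perturbation of independent gapped spins. Such a system has a unique infinite-volume ground state, with a gap and exponentially decaying correlations [13]. For each $0<h<4J$, the Bragg peak is thus present at small $\Gamma$ and absent at large $\Gamma$. There is at least one symmetry-breaking quantum phase transition between the two regimes.

This does not contradict the data of Ref. [4]. At $h=2J$ and $\Gamma=0.5J$, perturbation theory puts the scale that splits the ice states near $0.004J$ [6]. The main simulations of Ref. [4] were at $T=0.1J$, and the effective temperature of the annealer was about $0.4J$. This comparison is only an estimate and plays no role in the proof.

## IV. CONCLUSION AND OUTLOOK

We have proved that a weak transverse field crystallizes kagome ice throughout $0<h<4J$, and that the ordering vector is the one predicted in Ref. [1]. The degeneracy does not survive, and at zero temperature the crossover of Ref. [4] becomes a phase transition.

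The results have limits. We have not computed $c$, and the value given by this proof is very small. The order parameter $\Phi$ involves several spins, and we have not shown that the Bragg peak of a single $\sigma^z$ is nonzero. The argument does not distinguish plaquette order from star order. It also leaves open the ordering temperature and the absence of order at $h=0$. For the last question, Theorem 2 reduces the search for diagonal Bragg peaks to $q=0$ and $\pm Q$.

## APPENDIX A: PROOF OF LEMMA 1

**Generating the right half-plane.** Write $\mathrm{ad}=[H,\cdot\,]$. Call an operator *available* if it is obtained from the left operators $\sigma^z_e$ by linear combinations, products and $\mathrm{ad}$. We use

$$\mathrm{ad}\,\sigma^z_e=2i\Gamma\sigma^y_e,\qquad\mathrm{ad}\,\sigma^x_e=2i\sigma^y_e\Big(h+J\sum_{e'\sim e}\sigma^z_{e'}\Big). \tag{A1}$$

The first identity shows that when $\sigma^z_e$ is available, so are $\sigma^y_e$ and $\sigma^x_e$. The second then makes the sum of $\sigma^z$ over the neighbors of $e$ available.

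Suppose all spins up to some mirror are available. Let $e_i$ be the spins on that mirror and $e'_i$ those on the next one. Number the spins in between by integers, so that the cells of the strip are $(e_i,2i,2i+1)$ and $(2i+1,2i+2,e'_i)$. Put

$$S^\alpha_i=\sigma^\alpha_{2i}+\sigma^\alpha_{2i+1},\qquad d_i=\sigma^z_{2i}-\sigma^z_{2i+1}.$$

1. Equation (A1) at $e_i$ makes $S^z_i$ available. We then obtain $S^y_i$ from $\mathrm{ad}\,S^z_i$, and $S^x_i$ from a commutator.

2. The operator $\Sigma_i=\frac14\sum_\alpha(S^\alpha_i)^2-1$ swaps the spins $2i$ and $2i+1$. Hence the following operator is available:
$$-\Sigma_i\,\mathrm{ad}\,\Sigma_i=H-\Sigma_iH\Sigma_i=Jd_i\big(\sigma^z_{2i-1}+\sigma^z_{e'_{i-1}}-\sigma^z_{2i+2}-\sigma^z_{e'_i}\big).$$

3. Commutators of this operator with the $S^\alpha_{i-1}$ give $d_i\sigma^\alpha_{2i-1}$ for $\alpha=x,y,z$. The product of these three operators is $id_i^3=4id_i$. So $\sigma^z_{2i}$ and $\sigma^z_{2i+1}$ are separately available.

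4. Equation (A1) at the spin $2i+1$ now gives $\sigma^z_{e'_i}$.

We have advanced by one mirror, using a bounded number of operations on nearby spins.

**Counting.** By the Leibniz rule, an available operator is a linear combination of monomials

$$\mathrm{ad}^{k_p}(\sigma^z_{e_p})\cdots\mathrm{ad}^{k_1}(\sigma^z_{e_1}),\qquad e_1,\dots,e_p\text{ left}.$$

Let $n$ bound the degrees $\sum_i(k_i+1)$, and let $A\ge1$ bound the sum of the absolute coefficients. Advancing by one mirror replaces $(n,A)$ by at most $(Cn,(\Lambda nA)^C)$.

The function $f$ is a combination of at most $2^{CR^2}$ products of at most $CR^2$ spins, with coefficients bounded by one. After $CR$ advances, it therefore has such an expansion with

$$n\le C^R,\qquad\log A\le\Lambda C^R.$$

All the spins used lie within distance $CR$ of the base point. Let $B$ be the ball of radius $C(R+n)$, so that $|B|\le C^R$.

**From commutators to worldlines.** Fix the configuration outside $B\times(-1,1)$. Inside, the system evolves with a Hamiltonian $H_B(\tau)$ that has time-dependent fields on its boundary only. Let $\mathcal U(t,s)$ be its imaginary-time propagator.

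A conditional correlation function is a matrix element of a time-ordered product, divided by the corresponding matrix element of $\mathcal U(1,-1)$. The propagators in the numerator have total norm at most $e^{\Lambda|B|}$. The denominator is at least $e^{-\Lambda|B|}$. This follows by bounding the diagonal part of $H_B$ and using that all entries of $\exp(2\Gamma\sum_{e\in B}\sigma^x_e)$ are at least $e^{-\Lambda|B|}$.

For $Y$ supported away from the boundary,

$$\frac d{ds}\big[\mathcal U(t,s)\,Y\,\mathcal U(s,r)\big]=\mathcal U(t,s)\,(\mathrm{ad}\,Y)\,\mathcal U(s,r). \tag{A2}$$

In each monomial, replace $\mathrm{ad}^{k_i}(\sigma^z_{e_i})$ by the $k_i$-th difference quotient of $\sigma_{e_i}(\tau)$ with step $\eta$. Use consecutive disjoint time intervals in $[0,n\eta]$, in the order of the factors. Let $O$ be the real part of the resulting polynomial.

By Eq. (A2), each quotient is an average of insertions of $\mathrm{ad}^{k_i}(\sigma^z_{e_i})$ over its interval. Move these insertions to time zero, starting with the earliest. Using Eq. (A2) again, together with $\|\mathrm{ad}^k\sigma^z_e\|\le(\Lambda|B|)^k$, the total error is at most

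$$A\,n^2\eta\,(\Lambda|B|)^{n+1}e^{\Lambda|B|}\le\eta\,e^{\Lambda C^R}.$$

Choose $\eta=\delta e^{-\Lambda C^R}$, with $\Lambda$ large enough that $n\eta<1$. Then $\|O\|_\infty\le A(2/\eta)^n$, which has the stated form after enlarging the constants.

For a polynomial at several times, make the same replacement at each time. Take $\eta$ small compared with the spacing of the times, and a box that contains all of them. ∎

## APPENDIX B: PROOF OF LEMMA 2

We compare with a tilted measure on a rectangular torus. A similar combination of tilting and determination from neighboring layers appears for classical spin models in Ref. [11].

By density, we may assume that $F$ is a polynomial. Take $m$ parallel to $a_1$. Given $\delta$, let $O$ be the left polynomial that Lemma 1 provides for $F\,\theta F$. It is supported within some number $\ell$ of strips to the left of $m$. Let $\mathcal G$ be the group generated by translations along $a_1$, integer time shifts, and the reflections in every $\ell$-th mirror parallel to $m$, starting from $m$.

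Work at integer inverse temperature $\beta$. Let $\mathbb T'$ be the torus with periods $La_1$ and $(L'/2)t_1$, where $L'$ is a multiple of $2\ell$ and $L\le L'<L+2\ell$. Tilt its worldline measure by $e^{-\lambda V'}$, where $0<\lambda\le1$ and $V'$ is the sum of the $N'$ images of $O$ under $\mathcal G$.

The mirror $m$ and the opposite mirror cut $\mathbb T'$ in two. Given the worldlines on them, the two halves are independent and identically distributed. So the tilted measure $\mathbb E'_\lambda$ is reflection positive. In the box of Lemma 1, the tilt changes conditional expectations by $O(\lambda)$. Hence

$$\mathbb E'_\lambda[O]\ge\mathbb E'_\lambda[F\,\theta F]-\delta-O(\lambda)\ge-\delta-O(\lambda).$$

Here and below, the implicit constants may depend on $O$ and the couplings, but not on $L$, $\beta$ or $\lambda$.

Removing $O(L)$ spins from $\mathbb T'$ and from the rhombic torus leaves the same cylinder. Tilt the rhombic torus by the $N$ images of $O$ that lie in this cylinder. Then $N$ is of order $L^2\beta$, and $N'-N=O(L\beta)$. The logarithms of the two partition functions $Z(\lambda)$ and $Z'(\lambda)$ differ by $O(L\beta)$, including at $\lambda=0$.

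Jensen's inequality and the symmetry of the untilted rhombic measure $\mathbb E_{L,\beta}$ give the first inequality below. Convexity of $\log Z'$ gives the second:

$$\log\frac{Z(\lambda)}{Z(0)}\ge-\lambda N\,\mathbb E_{L,\beta}[O],\qquad\log\frac{Z'(\lambda)}{Z'(0)}\le-\lambda N'\,\mathbb E'_\lambda[O].$$

Thus $\mathbb E_{L,\beta}[O]\ge\mathbb E'_\lambda[O]-O(1/(\lambda L))$. Let $\beta\to\infty$, then $L\to\infty$ along the subsequence, and then $\lambda\to0$. We obtain $\mathbb E[O]\ge-\delta$, and so $\mathbb E[F\,\theta F]\ge-2\delta$. Since $\delta$ was arbitrary, the lemma follows. ∎

## APPENDIX C: DEFECTS ARE RARE

Set $\tau_0=(\Gamma\Delta)^{-1/2}$ and $I_k=[k\tau_0,(k+1)\tau_0]$. A *block* is a pair $(v,k)$. It is *active* if a spin of $v$ flips during $I_k$, and *static* if $v$ is a defect throughout $I_k$. It is *bad* if it is active or static. We claim that, for every finite set $S$ of blocks,

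$$\mathbb P(\text{all blocks of }S\text{ are bad})\le\varepsilon^{|S|}, \tag{C1}$$

where $\varepsilon$ depends only on $\Gamma/\Delta$ and tends to zero with it.

**Active blocks.** Let $\mathcal N$ count the flips belonging to blocks of $S$. On a torus, weighting these flips by $z\ge1$ multiplies the corresponding transverse fields by $z$. Bounding the norm of each time step gives

$$\mathbb E\,z^{\mathcal N}\le e^{3|S|\Gamma\tau_0z},$$

and this passes to the limit. If all blocks of $S$ are active, then $\mathcal N\ge|S|/2$. Taking $z=1/(\Gamma\tau_0)$, this event has probability at most $[e^3(\Gamma/\Delta)^{1/4}]^{|S|}$.

**Static blocks.** Let $\pi(S)$ be the probability that all blocks of $S$ are static. Let $S_k$ be the set of cells in layer $k$ of $S$. Let $\partial S$ be the set of pairs $(e,k)$ for which $e$ lies on the boundary of $S_k$.

On a torus with ground energy $E_0$, let $E(S_k)$ be the lowest energy among states in which all cells of $S_k$ are defects. The projected propagators give

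$$\pi(S)\le\prod_ke^{-\tau_0(E(S_k)-E_0)}.$$

In a minimizing state, reset all spins of the cells in $S_k$ to a fixed ice configuration. The energy of each such cell drops by at least $\Delta$. That of each adjacent cell rises by at most $12J$. The transverse energy rises by at most $\Gamma$ per reset spin. Hence, in the limit,

$$G(S):=\log\pi(S)+\tau_0(\Delta-3\Gamma)|S|\le12J\tau_0|\partial S|.$$

Let $b\ge0$ be the smallest constant such that $G(S)\le b|\partial S|$ for all $S$. We show that $b=0$.

Fix one of the three mirror directions. Split $\partial S$ into the part $\partial_\parallel S$ on mirrors of this direction and the remainder $\partial_\times S$. Put $\tilde G(S)=G(S)-b|\partial_\times S|$. For such a mirror, let $S^\pm$ consist of the part of $S$ on one side together with its reflection. Lemma 2 and Cauchy–Schwarz give $\pi(S)^2\le\pi(S^+)\pi(S^-)$, so

$$2\tilde G(S)\le\tilde G(S^+)+\tilde G(S^-).$$

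Call a mirror a *break* if it carries an element of $\partial_\parallel S$. Fix $K$ and consider the sets with at most $K$ blocks in each strip between adjacent mirrors. This class is closed under $S\mapsto S^\pm$. Let $u_j$ be the supremum of $\tilde G$ over those sets with at most $2j$ breaks. Since $\tilde G\le b|\partial_\parallel S|\le4bKj$, each $u_j$ is finite and $u_0\le0$.

If $S$ has $2j-1$ or $2j$ breaks, reflect in its $j$-th break. One of $S^\pm$ then has $2j-2$ breaks, and the other has at most $2j$. Thus

$$u_j\le\max\{u_{j-1},\tfrac12(u_{j-1}+u_j)\},$$

which forces $u_j\le u_{j-1}$. Since $K$ was arbitrary, $G(S)\le b|\partial_\times S|$ for all $S$. Averaging over the three directions gives $G(S)\le\frac23b|\partial S|$, so $b=0$. We conclude that

$$\pi(S)\le e^{-\tau_0(\Delta-3\Gamma)|S|},\qquad\tau_0\Delta=(\Delta/\Gamma)^{1/2}.$$

Finally, if all blocks of $S$ are bad, then at least half are active or at least half are static. A union bound over the subsets of $S$ proves Eq. (C1). ∎

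## APPENDIX D: PROOF OF LEMMA 3

We work on the honeycomb lattice, with its graph distance and with edges oriented from upward to downward cells. The equations

$$\sum_{e\in v}p_e=N_v-1 \tag{D1}$$

say that the flow $p$ has divergence equal to the charge $\pm(N_v-1)$, with the sign given by the sublattice.

**Neutral clusters.** Two blocks are adjacent if they share a spin in the same layer, or have the same cell in consecutive layers. Each block has five neighbors. By Eq. (C1), all connected clusters of bad blocks are almost surely finite when $\varepsilon$ is small.

The total charge of a cluster is constant in time. Indeed, a flip moves charge between two adjacent bad blocks. Also, a defect present at time $k\tau_0$ makes both of its blocks $(v,k-1)$ and $(v,k)$ bad. A finite cluster is therefore neutral.

Project each cluster that meets layer $0$ onto the honeycomb lattice. Let $\mathcal S$ be the set of edges with both ends in one such projection. Each projection is connected, so it carries a flow whose divergence is the time-zero charge of its cluster. By Eq. (C1), each edge meets only finitely many projections. Adding these flows gives a solution $p^0$ of Eq. (D1) at time zero, supported on $\mathcal S$.

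**Heavy paths.** We adapt the path counting used for minimum-weight decoding [12]. Call a finite simple path or cycle *heavy* if at least half its edges lie in $\mathcal S$. Let $\mathcal S^*$ be the union of all heavy paths and cycles. Let $r(v)$ be the largest distance from $v$ to a vertex of its component in $\mathcal S^*$. If $\varepsilon$ is small enough in terms of $\gamma$, then

$$\mathbb P(r(v)\ge R)\le\gamma^R\qquad(R\ge1). \tag{D2}$$

The same bound holds for $R\ge5$ if $\mathcal S$ is enlarged by any one fixed edge.

To prove this, take a shortest chain of intersecting heavy paths or cycles from $v$ to distance $R$. Only consecutive members of the chain meet. So its union has $n\ge R$ edges, and at least $n/4$ of them lie in $\mathcal S$, or at least $n/4-1$ if an edge was added.

Let $m\ge1$ be the total number of blocks in the clusters that supply these edges. They supply at most $3m/2$ edges, so $n\le6m+4$. Form the union of these clusters, their projections placed in layer $0$, and the chain placed in layer $0$. It is a connected set containing $(v,0)$, and its size $N$ satisfies

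$$R\le N\le n+1+2m\le13m.$$

At least $N/13$ of its blocks are bad. There are at most $(5e)^N$ connected sets of size $N$ containing $(v,0)$. By Eq. (C1), the probability is at most $\sum_{N\ge R}(10e\,\varepsilon^{1/13})^N$, which proves Eq. (D2).

**The dressing.** For a finite vertex set $V$, minimize $\sum_e|p_e|$ over real flows on the edges touching $V$, subject to Eq. (D1) at the vertices of $V$. Among the minimizers, let $p^V$ be the one of least Euclidean norm. It depends only on the time-zero spins. If $V$ is a ball of radius $R$, sending each charge to the boundary shows that $|p^V_e|\le CR^3$.

Every minimizer $p$ is supported on $\mathcal S^*$. To see this, suppose $p_e\ne0$ with $e\notin\mathcal S$. The flow $p-p^0$ has zero divergence in $V$. By flow decomposition, $e$ lies on a simple cycle, or on a simple path with both ends outside $V$, along which $p-p^0$ points forward. Subtracting a small multiple $t$ of this path from $p$ preserves the constraints. It lowers $|p|$ by $t$ on each edge outside $\mathcal S$, and raises it by at most $t$ on each edge in $\mathcal S$. By minimality, the path is heavy.

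Both minimizations therefore split over the components of $\mathcal S^*$. On a component contained in $V$, the flow $p^V$ is the optimum for that component alone, and does not depend on $V$.

Let $p^{(R)}_e$ be the value of $p^V_e$ when $V$ is the ball of radius $R$ around $e$. By Eq. (D2), it equals a limit $p_e$ except with probability $\gamma^R$. The limit solves Eq. (D1), is supported on $\mathcal S^*$, and is a covariant function of the time-zero spins. Define

$$\tilde n_e=n_e-p_e.$$

**Property (a).** In $F_j=\pm(\tilde n_e-\tilde n_{e'})$, replace $p$ by $p^{(R)}$. The result is odd of radius $CR$. Let $f_R$ be the difference between successive truncations, with $f_1$ the first truncation. It is bounded by $CR^3$ and vanishes except with probability $\Lambda\gamma^R$.

**Property (b).** Let $\sigma^e$ be $\sigma$ with the spin $e$ flipped, and put $\nabla_eW=W(\sigma^e)-W(\sigma)$. For a real local function $W$ on a torus and $\tau\ge0$,

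$$\begin{aligned}\|W(\tau)-W(0)\|_2^2&=2\langle W\Psi,(1-e^{-\tau(H-E_0)})W\Psi\rangle\\&\le\tau\Gamma\sum_{e,\sigma}\Psi(\sigma)\Psi(\sigma^e)(\nabla_eW)^2\\&\le\tau\Gamma\sum_e\mathbb E(\nabla_eW)^2.\end{aligned} \tag{D3}$$

This bound passes to the limit measure.

Both $\sigma$ and $\sigma^e$ have a solution of Eq. (D1) supported on $\mathcal S\cup\{e\}$. The analysis of the dressing therefore applies to both, with this enlarged set. In particular, $p^{(R)}_{e'}-p^{(R-1)}_{e'}$ vanishes before and after any given flip, except with probability $\Lambda\gamma^R$. It depends on only $CR^2$ spins. Hence the truncations of $W=\sum_xg(x)\varphi(x)$ converge on both sides of Eq. (D3), and the inequality holds for this $W$.

Flipping $e$ changes $\tilde n$ only on the component of $(\mathcal S\cup\{e\})^*$ that contains $e$. If this component has radius $r$, the change is at most $Cr^3$ per edge. The change of $\varphi$ can then be chosen to vanish beyond distance $Cr$ from $e$, and to be at most $Cr^4$. For real $g$, Cauchy–Schwarz and Eq. (D2) give

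$$\sum_e\mathbb E(\nabla_eW)^2\le\Lambda\sum_{r\ge1}\gamma^rr^{10}\sum_e\sum_{|x-e|\le Cr}g(x)^2\le\Lambda\sum_xg(x)^2.$$

For complex $g$, treat the real and imaginary parts separately.

**Property (c).** If a cycle of $\mathcal S^*$ surrounds $x\in\mathcal L$, then each vertex $v$ on it has $r(v)\ge\max(1,|v-x|/C)$. By Eq. (D2), this has probability at most $1/16$ when $\gamma$ is small.

Suppose that neither $x$ nor $y$ is surrounded, and fix a path in $\mathcal L$ from $y$ to $x$. For each component of $\mathcal S^*$, there is another such path that avoids that component. The two paths form a closed loop. The flux of the component's flow through the loop is an integer combination of charges. So $p$ contributes an integer to $\varphi(x)-\varphi(y)$, and so do the $n_e$.

What remains is $-\frac13$ for each step along $a_1$, $a_2-a_1$ or $-a_2$, and $+\frac13$ for each reverse step. By the definition of $Q$, these terms give the phase $e^{iQ\cdot(x-y)}$. ∎

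## References

[1] R. Moessner, S. L. Sondhi and P. Chandra, Phys. Rev. Lett. **84**, 4457 (2000); R. Moessner and S. L. Sondhi, Phys. Rev. B **63**, 224401 (2001).

[2] R. Moessner, S. L. Sondhi and P. Chandra, Phys. Rev. B **64**, 144416 (2001); T. Schlittler, T. Barthel, G. Misguich, J. Vidal and R. Mosseri, Phys. Rev. Lett. **115**, 217202 (2015).

[3] G. Chen, arXiv:1910.08927.

[4] P. Narasimhan, S. Humeniuk, A. Roy and V. Drouin-Touchette, arXiv:2310.06698.

[5] K.-H. Wu, Y.-P. Huang and Y.-J. Kao, Phys. Rev. B **99**, 134440 (2019).

[6] R. C. Farrell, Y. Zhan, L. Katschke, L. Pollet, I. T. Rosen and J. C. Halimeh, arXiv:2605.26245.

[7] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978); F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[8] M. Aizenman and H. Duminil-Copin, Ann. Math. **194**, 163 (2021).

[9] M. Aizenman, S. Goldstein and J. L. Lebowitz, J. Stat. Phys. **103**, 601 (2001).

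[10] H. J. Borchers, Nuovo Cimento **19**, 787 (1961); H. Araki, Helv. Phys. Acta **36**, 132 (1963).

[11] *Universal rotational invariance of three-dimensional spin models*, arXiv:2612.26587, Sec. 7.3.

[12] E. Dennis, A. Kitaev, A. Landahl and J. Preskill, J. Math. Phys. **43**, 4452 (2002).

[13] D. A. Yarotsky, J. Math. Phys. **45**, 2134 (2004); J. Stat. Phys. **118**, 119 (2005).
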